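\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{nota}{Notations}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\w}{\widetilde}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}
\title{Purity for torsors under semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

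\begin{abstract}
Let $G$ be a semisimple group over a field $k$. We prove that, unless $G$ is special, purity for $G$-torsors fails on some smooth affine $k$-variety, as conjectured by Antieau and Williams. We also show that $n+1$ is the least dimension in which purity can fail for $PGL_n$ on a smooth affine variety over an infinite field.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $G$ be a smooth affine group over a field $k$, and let $X$ be a smooth $k$-variety with function field $K$. A class in $H^1(K,G)$ is \emph{unramified} if it comes from $H^1(\OO_{X,x},G)$ for every point $x\in X$ of codimension one. One says that \emph{purity holds for $G$ on $X$} if every unramified class is the generic fibre of a $G$-torsor on $X$. Colliot-Th\'el\`ene and Sansuc \cite[Question 6.4]{CTS79} asked whether this is always so for reductive $G$.

Torsors under $PGL_n$ correspond to Azumaya algebras of degree $n$. For this group the question goes back to Auslander and Goldman \cite{AG60}. It asks whether an unramified central simple $K$-algebra must contain an Azumaya order.

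The group $G$ is \emph{special} if $H^1(K,G)$ is trivial for every field $K\supset k$, and then purity holds for a trivial reason. The special reductive groups over an arbitrary field were classified by Huruguen \cite{Hur16}. For other groups, the following is known.

Purity holds for tori, and it holds for all reductive groups when $\dim X\leq 2$ \cite{CTS79}. For $PGL_n$ the second statement is due to Auslander and Goldman.

There are many positive results when $X$ is replaced by the spectrum of a regular local ring, such as the theorem of Chernousov and Panin for $G_2$ \cite{CP07}. We refer to Elmanto-Kulkarni-Wendt \cite{EKW22} for this local question, which is not our subject.

Antieau and Williams \cite{AW14} found a counterexample for $PGL_2$ on a smooth affine complex variety of dimension $6$. In \cite{AW15} they extended it to $PGL_p$ for all primes $p$. They conjectured there that, for every non-special semisimple $k$-group, purity fails on some smooth affine $k$-variety.

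To our knowledge, these results leave open every simply connected non-special group, as well as the least dimension of a counterexample. The purpose of this paper is to prove the conjecture over every field, and to find the least dimension for $PGL_n$.

We borrow one tool from Fan's computation of the cohomology of $BPU(4)$ \cite{Fan24}, which builds on the work of Gu \cite{Gu21}. In two auxiliary lemmas, characteristic classes are examined on a maximal torus, where the action of the scalars is recorded by the operator $\nabla=\sum\partial/\partial v_i$. As in those papers, the Brauer class is carried from a small group to a large one by a block diagonal embedding. From \cite{AW14,AW15} we take the idea of approximating the classifying space of a larger group than $G$. The obstruction that we use is a finite-dimensional form of the rigidity of maps between classifying spaces found by Adams and Mahmud \cite{AM76}.

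\section{Main results}\label{sec:results}
\begin{nota}
A \emph{variety} is a geometrically integral separated scheme of finite type over a field. We write $k_s$ for a separable closure of $k$, $R_{F/k}$ for Weil restriction, and $R(H)$ for the representation ring of $H$. The vector bundle associated with a torsor $E$ and a representation $V$ is denoted by $V_E$.

A \emph{counterexample for $G$ over $k$} is a triple $(X,U,\xi)$ with the following properties: $X$ is a smooth affine $k$-variety, $U\subset X$ is open with complement of codimension at least $3$, $\xi$ is a $G$-torsor on $U$, and no $G$-torsor on $X$ has the same generic fibre as $\xi$. Purity then fails for $G$ on $X$.

Let $\Lambda$ be the character lattice of a split torus. For $\rho=\sum m_\lambda e^\lambda\in\Zz[\Lambda]$ put
\[
\sum_i c_i(\rho)=\prod_\lambda(1+\lambda)^{m_\lambda},\qquad s_i(\rho)=\sum_\lambda m_\lambda\lambda^i,
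\]
so that $c_i(\rho),s_i(\rho)\in S^i\Lambda$ and $s_0(\rho)=\rk\rho$. For the diagonal torus of $GL_n$ we have $S^*\Lambda=\Zz[v_1,\dots,v_n]$. Let $\sigma_i$ be the elementary symmetric polynomials and $\nabla=\sum\partial/\partial v_i$. If $\rho$ is homogeneous of degree $j$, then $\nabla\lambda=j$ for each weight $\lambda$ of $\rho$, whence
\begin{equation}\label{eq:nabla}
\nabla s_i(\rho)=ij\,s_{i-1}(\rho).
\end{equation}

Let $G'$ be an absolutely simple simply connected group, and let $\theta$ be the coroot of a long root. The \emph{Dynkin index} of a representation $V$ is $d_V=-c_2(V)(\theta)=\frac12s_2(V)(\theta)$. It is positive if $V$ is faithful. A homomorphism between two such groups \emph{has index $1$} if restriction along it preserves Dynkin indices. This is the case if it takes the coroot of a long root to the coroot of a long root.
\end{nota}

The result that we extend is the following.

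\begin{thm}[Antieau-Williams \cite{AW15}]\label{thm:AW}
For each prime $p$, purity fails for $PGL_p$ on a smooth affine complex variety of dimension $2p+2$.
\end{thm}

Our first theorem settles their conjecture.

\begin{thm}\label{thm:main}
Let $G$ be a connected semisimple group over a field $k$. The following are equivalent.
\begin{enumerate}[(a)]
\item Purity holds for $G$ on every smooth affine $k$-variety.
\item $G$ is special.
\item $G\cong\prod_iR_{F_i/k}G_i$, where the $F_i/k$ are finite separable extensions and each $G_i$ is a split group $SL_n$ or $Sp_{2n}$.
\end{enumerate}
If these conditions fail, there is a counterexample for $G$ over $k$.
\end{thm}

The equivalence of (b) and (c) is known \cite{Hur16}. Most of the proof applies to reductive groups.

\begin{thm}\label{thm:reductive}
Let $G$ be a connected reductive $k$-group whose derived group is not a product of Weil restrictions of inner forms of groups $SL_n$ and $Sp_{2n}$. Then there is a counterexample for $G$ over $k$. In particular, a split reductive group satisfies purity on all smooth affine $k$-varieties if and only if it is special.
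\end{thm}

The varieties in these two theorems have large dimension. For $PGL_n$ we find the exact threshold.

\begin{thm}\label{thm:PGL}
Let $n\geq2$.
\begin{enumerate}[(a)]
\item Purity holds for $PGL_n$ on every smooth affine variety of dimension at most $n$ over an infinite field.
\item Purity fails for $PGL_n$ on a smooth affine variety of dimension $n+1$ over a field $\Qq(t_1,\dots,t_r)$.
\end{enumerate}
\end{thm}

The case $n=2$ shows that the theorem of Auslander and Goldman in dimension $2$ cannot be improved.

\begin{cor}
There is a smooth affine threefold whose function field carries an unramified quaternion algebra with no Azumaya order.
\end{cor}

We do not know whether such a threefold exists over an algebraically closed field.

In the next three sections we construct a family of triples $(X,U,\xi)$, and we obstruct the extension of $\xi$, first by its Brauer class and then by its Rost invariant. The theorems are proved in Sections \ref{sec:proof main} and \ref{sec:proof PGL}.

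\section{Approximations of classifying spaces}\label{sec:approx}
\subsection{The varieties $X$ and $U$}
Fix a nonzero finite \'etale $k$-algebra $F$, an Azumaya $F$-algebra $A$ of constant degree $a\geq2$, and a closed subgroup $Z\subset R_{F/k}\mu_a$. For $m\geq1$ put
\[
\w H_0=R_{F/k}SL_1(A),\qquad \w H=R_{F/k}\bigl(SL_m(A)\times SL_{m+1}(A)\bigr).
\]
We embed $Z$ in both groups as scalars, diagonally in the second case, and set $H_0=\w H_0/Z$ and $H=\w H/Z$.

Let $\MM$ be the affine space over $k$ of $(m+1)\times m$ matrices with entries in $A$. The group $H$ acts on it by $(g,h)\cdot x=hxg^{-1}$. Let $\MM^\circ\subset\MM$ be the open set of split injections. Over $k_s$ it is a product of copies of the variety of injective $(ma+a)\times ma$ matrices. Thus $\MM\setminus\MM^\circ$ has codimension $a+1\geq3$, and $\MM^\circ$ is a single orbit. The stabilizer of the standard inclusion is $P=\w P/Z$, where $\w P$ consists of the pairs
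\[
\Bigl(g,\begin{pmatrix}g&*\\0&u\end{pmatrix}\Bigr),\qquad u\in\w H_0.
\]
The entry $u$ gives a homomorphism $\w P\to\w H_0$ which is the identity on $Z$, and hence a homomorphism $P\to H_0$.

Next choose a faithful representation $J$ of $H$ and an integer $M\geq2$. With $L=\dim J+M$, let
\[
S=\{(\iota,\pi)\in\Hom(J,k^L)\times\Hom(k^L,J):\pi\iota=1\}\cong GL_L/GL_M.
\]
This is an affine version of the approximations of Totaro \cite{Tot99}. Define
\[
Y=\MM\times S,\qquad X=Y/H,\qquad U=(\MM^\circ\times S)/H=S/P.
\]
The $P$-torsor $S\to U$ induces the $H$-torsor $Y|_U$. It also induces an $H_0$-torsor on $U$, which we call $\xi_0$.

Let $T$ be a maximal torus of $\w H_{k_s}$, with character lattice $\Lambda$ and Weyl group $W$. Then $R(\w H_{k_s})=\Zz[\Lambda]^W$.

\begin{lem}\label{lem:X}
\begin{enumerate}[(a)]
\item $X$ is a smooth affine $k$-variety, and $X\setminus U$ has codimension at least $3$.
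\item For every field $k'\supset k$, the maps $R(\w H_{k'})\to K_0^{\w H}(Y_{k'})$ and $R(H_{k'})\to K_0(X_{k'})$ are surjective, and $\Pic X_{k'}=0$.
\item The equivariant Chow group $CH^i_T(Y_{k_s})$ is $S^i\Lambda$ for $i\leq M$.
\end{enumerate}
\end{lem}
\begin{proof}
The variety $S/H=GL_L/(H\times GL_M)$ is affine because $H\times GL_M$ is reductive, and $X$ is a vector bundle over it. This gives (a).

Forgetting $\pi$ makes $Y$ an equivariant torsor under a vector bundle. Its base is an open subset of the representation $\MM\times\Hom(J,k^L)$ whose complement has codimension $M+1$. So (c) and the two surjectivity statements follow from homotopy invariance and localization for equivariant Chow groups \cite{EG98} and equivariant $K$-theory \cite{Tho87}. Finally, $\det:K_0(X_{k'})\to\Pic X_{k'}$ is onto, and the semisimple group $H_{k'}$ has no nontrivial character.
\end{proof}

\subsection{Equivariant bundles of small rank}
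The proof of the next lemma is postponed to Section \ref{sec:characters}.

\begin{lem}\label{lem:rigid}
Let $N\geq1$, and let $\Lambda$ and $W$ be the weight lattice and the Weyl group of a product of groups $SL_n$, each with $n>\max(N,4)$. For every prime power $p^s$ there is an integer $M>N$ with the following property. If $\rho=\sum m_\lambda e^\lambda\in\Zz[\Lambda]^W$ satisfies $c_i(\rho)=0$ for $N<i\leq M$, then
\[
\sum_{\lambda\in\alpha}m_\lambda\equiv0\pmod{p^s}\quad\text{for every nonzero class }\alpha\in\Lambda/p^s\Lambda.
\]
\end{lem}

Given $N$ and $p^s$, we say that $X$ is \emph{adapted to $(N,p^s)$} if $ma>\max(N,4)$ and $M$ is as in the lemma. Such a choice is always possible: choose $m$ first, then $M$.

\begin{prop}\label{prop:small}
Suppose that $X$ is adapted to $(N,p^s)$. Let $\VV$ be an $\w H$-equivariant vector bundle of rank at most $N$ on $Y_{k_s}$.
\begin{enumerate}[(a)]
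\item The class $2c_2(\VV)\in CH^2_T(Y_{k_s})=S^2\Lambda$ is divisible by $p^s$.
\item If $Z$ is killed by $p$ and acts on $\VV$ through a nontrivial character $\chi$, then $p^s$ divides $\rk\VV$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:X}, the class of $\VV$ comes from some $\rho\in\Zz[\Lambda]^W$, and $c_i(\rho)=c_i(\VV)=0$ for $N<i\leq M$. So Lemma \ref{lem:rigid} applies to $\rho$.

Modulo $p^s$, the square $\lambda^2$ depends only on the class of $\lambda$ in $\Lambda/p^s\Lambda$, and it vanishes on the zero class. Hence $s_2(\rho)\equiv0\pmod{p^s}$. Since $c_1(\rho)\in\Lambda^W=0$, we have $s_2(\rho)=-2c_2(\rho)$. This proves (a).

The group $Z_{k_s}$ is diagonalizable and acts trivially on $Y_{k_s}$. So $R(\w H_{k_s})$ and $K_0^{\w H}(Y_{k_s})$ are compatibly graded by its characters. In (b) we may therefore take $\rho$ such that all its weights restrict to $\chi$. None of these weights lies in $p\Lambda$. Summing the congruences of Lemma \ref{lem:rigid} gives $\rk\rho\equiv0\pmod{p^s}$.
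\end{proof}

\section{On the Brauer class of $\xi_0$}\label{sec:brauer}
We begin with a standard consequence of Morita theory.

\begin{lem}\label{lem:morita}
Let $\Gamma=\w\Gamma/Z$ be the quotient of a reductive group by a finite central subgroup, and let $Y\to X$ be a $\Gamma$-torsor over a smooth variety. Let $V'\neq0$ be a representation of $\w\Gamma$ on which $Z$ acts through a character $\chi$, and put $\BB=\End(V')_Y$. Suppose that an Azumaya algebra $\Aa$ of degree $N$ on $X$ is generically Brauer equivalent to $\BB$. Then $Y$ carries a $\w\Gamma$-equivariant vector bundle of rank $N$ on which $Z$ acts through $\chi$.
\end{lem}
\begin{proof}
The Brauer group of a smooth variety injects into that of its function field. Hence $\Aa\otimes\BB^{\mathrm{op}}\cong\End(\mathcal F)$ for a vector bundle $\mathcal F$ of rank $N\dim V'$. Its pullback $\mathcal F_Y$ is a $\Gamma$-equivariant right module over $\End(V')\otimes\OO_Y$. The required bundle is $\mathcal F_Y\otimes_{\End(V')}V'$.
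\end{proof}

\begin{prop}\label{prop:brauer}
In Section \ref{sec:approx}, take $A=M_p(F)$ with $p$ prime, and let $\phi:H_0\to G$ be a homomorphism. Suppose that over $k_s$ there is a homomorphism $G\to PGL(V)$ whose composite with $\w H_0\to G$ lifts to a representation of $\w H_0$ on $V$, in which $Z$ acts through a nontrivial character $\chi$. Let $N=\dim V\geq1$ and $p^s>N$. If $X$ is adapted to $(N,p^s)$, then $(X,U,\phi_*\xi_0)$ is a counterexample for $G$.
\end{prop}
\begin{proof}
Suppose that a $G$-torsor $E$ on $X$ has the same generic fibre as $\phi_*\xi_0$. We extend scalars to $k_s$. The character $\chi$ extends to the product of groups $\mu_p$ containing $Z$. So $Z$ acts through $\chi$ on a suitable tensor product $V'$ of standard representations of the factors of $\w H$.

The algebra $\Aa=\End(V)_E$ is generically isomorphic to $\End(V)_{\xi_0}$. Both $\xi_0$ and $Y|_U$ are induced from the $P$-torsor $S\to U$. The representation $V\otimes V'^*$ of $\w P$ is trivial on $Z$, so it is a representation of $P$. The associated vector bundle on $U$ is a Morita equivalence between $\End(V)_{\xi_0}$ and $\End(V')_Y|_U$.

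By Lemma \ref{lem:morita}, $Y$ carries an $\w H$-equivariant vector bundle of rank $N$ on which $Z$ acts through $\chi$. Proposition \ref{prop:small}(b) now gives $p^s\mid N$, a contradiction.
\end{proof}

\section{On the Rost invariant of $\xi_0$}\label{sec:rost}
In this section $F$ is a field and $G'$ is an absolutely simple simply connected $F$-group. The Rost invariant is a map $H^1(K,G')\to H^3(K,\Qq/\Zz(2))$, defined for all fields $K\supset F$. We need the following facts, which hold in every characteristic. Here $H^4(-,\Zz(2))$ is \'etale motivic cohomology.

\begin{thm}[Kahn, Rost, Merkurjev]\label{thm:rost}
\begin{enumerate}[(a)]
\item For a smooth $F$-variety $B$ there is an exact sequence
\[
0\to CH^2(B)\to H^4(B,\Zz(2))\to H^3(F(B),\Qq/\Zz(2)),
\]
which is natural for smooth morphisms.
\item Let $J^\circ$ be an open subset of a representation of $G'$, with complement of codimension at least $3$, which is a $G'$-torsor over a variety $B$. There is a class $r\in H^4(B,\Zz(2))$ which restricts to the Rost invariant of the generic fibre of $J^\circ\to B$. For every representation $V$ it satisfies $c_2(V_{J^\circ})=\pm d_Vr$ modulo torsion.
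\item The Rost invariant is compatible with field extensions. On $H^1(K,G')$ it is unchanged by the automorphisms of $G'_K$.
\end{enumerate}
\end{thm}

For (a) see \cite[Theorem 1.1]{Kah96} and \cite{Mer16}, for (b) see \cite[Section 3]{Mer16}, and for (c) see \cite[Part II, Section 9]{GMS03}.

\begin{cor}\label{cor:c2}
Let $E$ and $E'$ be $G'$-torsors on a smooth $F$-variety $U$ whose generic fibres have the same Rost invariant. For every representation $V$ there is $\gamma\in CH^2(U)$ such that $c_2(V_E)-c_2(V_{E'})=d_V\gamma$ modulo torsion.
\end{cor}
\begin{proof}
Let $U'=(E\times_UE'\times J^\circ\times J^\circ)/(G'\times G')$. It is open in a vector bundle over $U$, with complement of codimension at least $3$, so $CH^2(U')=CH^2(U)$. The two projections $f,f':U'\to B$ are smooth, and they classify the pullbacks of $E$ and $E'$. Hence $f^*r-f'^*r$ vanishes at the generic point of $U'$. By Theorem \ref{thm:rost}(a) it lies in $CH^2(U')$. Now multiply by $\pm d_V$.
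\end{proof}

The next lemma is contained in \cite[Part II, Section 11]{GMS03}. The operator $\nabla$ gives a short proof.

\begin{lem}\label{lem:dynkin}
Let $A$ be a central simple $F$-algebra, and let $p$ be a prime dividing the order of $[A]\in\Br F$. Then $p$ divides the Dynkin index of every representation of $SL_m(A)$.
\end{lem}
\begin{proof}
Put $n=m\deg A$, a multiple of $p$. By Tits \cite{Tit71}, an irreducible representation of $SL_m(A)$ becomes over $F_s$ a sum of $e$ copies of an irreducible representation $\rho$ of $SL_n$. If the centre acts on $\rho$ by $z\mapsto z^j$, then $e$ is the index of $A^{\otimes j}$. If $p\nmid j$, then $p\mid e$ and we are done.

Suppose that $p\mid j$, and extend $\rho$ to a representation of $GL_n$ which is homogeneous of degree $j$. There are integers $b,b'$ with
\[
s_1(\rho)=b\,\sigma_1,\qquad s_2(\rho)=d_\rho\sum_iv_i^2+b'\sigma_1^2.
\]
Applying \eqref{eq:nabla} to $s_2(\rho)$ gives $2d_\rho+2nb'=2jb$. So $d_\rho=jb-nb'$ is divisible by $p$.
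\end{proof}

\begin{prop}\label{prop:rost}
Let $F/k$ be a finite separable field extension, $A$ a non-split central simple $F$-algebra, and $\phi:SL_1(A)\to G'$ a homomorphism of index $1$. In Section \ref{sec:approx} take $Z=1$, and regard $\xi_0$ as an $SL_1(A)$-torsor on $U_F$. For suitable $m$ and $M$, there is no $G'$-torsor on $X_F$ whose generic fibre has the same Rost invariant as that of $\xi'=\phi_*\xi_0$.
\end{prop}
\begin{proof}
Let $V$ be a faithful representation of $G'$, with $N=\dim V$ and $d=d_V$. Choose a prime $p$ dividing the order of $[A]$, and $s$ with $p^s\nmid2d$. Let $X$ be adapted to $(N,p^s)$.

Suppose that $E$ is such a torsor. By Corollary \ref{cor:c2},
\begin{equation}\label{eq:c2}
c_2(V_E)-c_2(V_{\xi'})=d\gamma\quad\text{modulo torsion}
\end{equation}
for some $\gamma\in CH^2(U_F)=CH^2(X_F)$.

Fix an embedding $F\subset k_s$ over $k$. The group $H_F$ has $SL_m(A)\times SL_{m+1}(A)$ as a direct factor, given by the multiplication map $F\otimes_kF\to F$. Let $\VV_0$ and $\VV_1$ be the equivariant bundles on $Y_{k_s}$ defined by the standard representations of these two groups. Let $\theta$ be a coroot of the first group, and define
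\[
\kappa:CH^2(X_F)\to CH^2_T(Y_{k_s})=S^2\Lambda\to\Zz
\]
by pullback followed by evaluation at $\theta$. We apply $\kappa$ to the three terms of \eqref{eq:c2}. All first Chern classes below vanish, so $c_2$ is additive.

First, $p^s$ divides $2\kappa(c_2(V_E))$ by Proposition \ref{prop:small}(a).

Second, on $(\MM^\circ\times S)_{k_s}$ the tautological map $\VV_0\to\VV_1$ is injective. Its cokernel $\mathcal Q$ is the rank $a$ bundle associated with $\xi_0$. As $\phi$ has index $1$,
\[
c_2(V_{\xi'})=d\,c_2(\mathcal Q)=d\bigl(c_2(\VV_1)-c_2(\VV_0)\bigr).
\]
The classes $c_2(\VV_1)$ and $c_2(\VV_0)$ take the values $0$ and $-1$ at $\theta$. Thus $\kappa(c_2(V_{\xi'}))=d$.

Third, a subvariety $D\subset X_F$ of codimension $2$ has $[D]=-c_2(\OO_D)$ \cite[Section 15.3]{Ful98}. By Lemma \ref{lem:X}(b), $CH^2(X_F)$ is therefore generated by the second Chern classes of representations of $H_F$. On such a class, $-\kappa$ is the Dynkin index of the restriction to $SL_m(A)$. So $p\mid\kappa(\gamma)$ by Lemma \ref{lem:dynkin}.

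It follows that $\kappa(c_2(V_E))=d(1+\kappa(\gamma))$ has the same $p$-adic valuation as $d$. Hence $p^s\mid 2d$, contrary to the choice of $s$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:reductive}}\label{sec:proof main}
We first show that the ground field may be enlarged. Then we find the subgroups to which Propositions \ref{prop:brauer} and \ref{prop:rost} apply.

\begin{lem}\label{lem:descent}
Let $k'/k$ be a finitely generated regular field extension. If there is a counterexample for $G_{k'}$ over $k'$, there is one for $G$ over $k$.
\end{lem}
\begin{proof}
Write $k'=k(B)$ with $B$ a smooth affine $k$-variety. After shrinking $B$, a counterexample $(X',U',\xi')$ over $k'$ spreads out to a triple $(X,U,\xi)$ over $B$. Here $X\to B$ is smooth and affine, $X$ is integral, and $X\setminus U$ is the closure of $X'\setminus U'$. The field $k(X)=k'(X')$ is regular over $k$, so $X$ is a $k$-variety. A torsor on $X$ with the same generic fibre as $\xi$ would restrict to such a torsor on $X'$.
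\end{proof}

\begin{lem}\label{lem:quasisplit}
Let $G'$ be a quasi-split absolutely simple simply connected $F$-group which is not isomorphic to $SL_n$ or $Sp_{2n}$. Over the rational function field $F(x,y)$ there are a quaternion division algebra $Q$ and a homomorphism $SL_1(Q)\to G'$ of index $1$.
\end{lem}
\begin{proof}
Suppose first that $G'$ has type ${}^2A_n$ with $n\geq2$. Then $G'=SU(h)$, where $h$ is an isotropic hermitian form of dimension $n+1$ over a quadratic field extension $F_1/F$. The form $h$ contains the orthogonal sum of a hyperbolic plane and some $\langle c\rangle$. A hyperbolic plane represents every scalar, so over $F(x,y)$ the form $\langle c,-cx\rangle$ is an orthogonal summand of $h$. Its special unitary group is $SL_1(Q)$, where $Q$ is the division algebra $(F_1/F,x)$. Over a separable closure this is the standard subgroup $SL_2\subset SL_{n+1}$, which has index $1$.

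In all other cases $G'$ contains the split group $G_2$, and the long roots of $G_2$ are long roots of $G'$. Indeed, for $B_n$ with $n\geq3$ and for $F_4$, the subdiagram $B_3$ gives $G_2\subset Spin_7\subset G'$. For $D_n$ with $n\geq4$, $E_6$, $E_7$ and $E_8$, the Dynkin diagram has a Galois-stable subdiagram $D_4$. This gives a quasi-split simply connected subgroup of type $D_4$. The subgroup fixed by all its pinned automorphisms is the split $G_2$.

Let $Q$ be the quaternion division algebra over $F(x,y)$ with parameters $x$ and $y$. Its Cayley-Dickson double $Q\oplus Q\ell$ with $\ell^2=1$ is the split octonion algebra. The group $SL_1(Q)$ acts on it by the automorphisms $q+q'\ell\mapsto q+(uq')\ell$ \cite[Chapter 2]{SV00}. The eight-dimensional representation has Dynkin index $2$ both for $G_2$ and for $SL_1(Q)$. So $SL_1(Q)\to G_2$ has index $1$.
\end{proof}

\begin{lem}\label{lem:inner}
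Let $F/k$ be a finite separable field extension, and let $G'$ be a non-split inner form of $SL_n$ or $Sp_{2n}$ over $F$. There is a finitely generated regular extension $k'/k$ such that, over the field $F\otimes_kk'$, there are a non-split central simple algebra $A$ and a homomorphism $SL_1(A)\to G'$ of index $1$.
\end{lem}
\begin{proof}
An inner form of $SL_n$ is itself a group $SL_1(A)$. So let $G'=Sp(B,\sigma)$, where $[B]$ has order $2$ and $\deg B=2n\geq4$. Let $\Sigma$ be the variety of right ideals of $B$ of reduced dimension $2$. Put $k'=k(R_{F/k}\Sigma)$ and $\Sigma'=(R_{F/k}\Sigma)_F$, so that $F'=F\otimes_kk'$ is the function field of $\Sigma'$. The variety $\Sigma$ has an $F'$-point, so $B_{F'}$ has index at most $2$.

We claim that $B_{F'}$ is not split. Since $2[B]=0$, the Pl\"ucker line bundle is defined on $\Sigma$. The variety $\Sigma'$ is a product of Weil restrictions of base changes of $\Sigma$. The Galois group permutes the Pl\"ucker classes of its geometric factors, which form a basis of $\Pic\Sigma'_{F_s}$. Each orbit sum is the norm of a line bundle, so it comes from $\Pic\Sigma'$. The exact sequence
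\[
\Pic\Sigma'\to(\Pic\Sigma'_{F_s})^{\mathrm{Gal}(F_s/F)}\to\Br F\to\Br F'
\]
now proves the claim.

Thus $B_{F'}=M_n(Q)$ for a quaternion division algebra $Q$. The involution $\sigma$ is adjoint to an even hermitian form $h$ over $Q$ with its canonical involution \cite[(4.2)]{KMRT98}. Some vector $v$ has $h(v,v)\neq0$, since otherwise $\mathrm{Trd}\,h(v,w)$ would vanish identically. Then $vQ$ is an orthogonal summand, and its isometry group is $SL_1(Q)$. Over a separable closure this is $Sp_2\subset Sp_{2n}$, which has index $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reductive}]
Let $\w G$ be the simply connected cover of the derived group, and let $C$ be the kernel of $\w G\to G$. Write $\w G=\prod_iR_{F_i/k}G_i$ with $G_i$ absolutely simple. By Lemma \ref{lem:descent} we may replace $k$ by the function field of the variety of Borel subgroups of $G$. This extension is regular, so it does not change the Galois action on the Dynkin diagram. All the $G_i$ are now quasi-split, and the hypothesis puts us in one of two cases.

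\emph{Case 1: every $G_i$ is $SL_n$ or $Sp_{2n}$, and $C\neq1$.} Let $p$ be a prime dividing the order of $C$, and let $Z\neq1$ be the kernel of $p$ on $C$. Let $F$ be the product of those $F_i$ for which $p$ divides the order of the centre of $G_i$. Then $Z\subset R_{F/k}\mu_p$. For each of these $i$ there is a block diagonal embedding $SL_p\to G_i$ which is the identity on $\mu_p$. Together they induce
\[
\phi:H_0=(R_{F/k}SL_p)/Z\to G.
\]
Over $k_s$, take an irreducible representation $V$ of $\w G$ whose highest weight is nontrivial on $Z$. The centre acts on $V$ by scalars, so we obtain $G\to G_{\ad}\to PGL(V)$. Proposition \ref{prop:brauer} gives a counterexample.

\emph{Case 2: some $G'=G_i$, defined over $F=F_i$, is not $SL_n$ or $Sp_{2n}$.} Replace $k$ by $k(x,y)$, and apply Proposition \ref{prop:rost} to the homomorphism of Lemma \ref{lem:quasisplit}. We obtain $X$, $U$ and a $G'$-torsor $\xi'$ on $U_F$. Let $\xi$ be the $G$-torsor on $U$ induced from $\xi'$ by $R_{F/k}G'\to G$. We show that $(X,U,\xi)$ is a counterexample.

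Suppose that a $G$-torsor on $X$ has the same generic fibre as $\xi$. Through $G\to R_{F/k}G'_{\ad}$ it gives a $G'_{\ad}$-torsor $\bar E$ on $X_F$. Over $K=F(X)$, this torsor is induced by $\xi'$. Let $C'$ be the centre of $G'$, and let $T'$ be a maximal torus in a Borel subgroup of $G'$. In the exact sequence
\[
1\to C'\to T'\to T'_{\ad}\to1,
\]
both tori are products of Weil restrictions of $\Gm$, because the Galois group permutes the fundamental weights and the simple roots.

The obstruction to lifting $\bar E$ to $G'$ lies in $H^2_{\mathrm{fppf}}(X_F,C')$, and it vanishes over $K$. The group $H^2(X_F,T')$ is a product of Brauer groups of smooth varieties, so it injects into $H^2(K,T')$. Hence the obstruction comes from $H^1(X_F,T'_{\ad})$. This is a product of Picard groups, and it is zero by Lemma \ref{lem:X}(b). So $\bar E$ lifts to a $G'$-torsor $E'$ on $X_F$.

The classes $E'_K$ and $\xi'_K$ have the same image in $H^1(K,G'_{\ad})$. They therefore differ by the action of some $z\in H^1_{\mathrm{fppf}}(K,C')$. Since $H^1(K,T')=0$, the class $z$ is the coboundary of some $t\in T'_{\ad}(K)$. Conjugating a cocycle by $t$ multiplies its class by $z^{\pm1}$, as one sees by lifting $t$ locally to $T'$. Thus an automorphism of $G'_K$ takes $\xi'_K$ to $E'_K$. By Theorem \ref{thm:rost}(c) they have the same Rost invariant, which contradicts Proposition \ref{prop:rost}.

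For the last assertion of the theorem, let $G$ be split. If its derived group is a product of groups $SL_n$ and $Sp_{2n}$, then $G$ is an extension of a split torus by a special group. It is then special and satisfies purity. Otherwise purity fails by what we have proved, and $G$ is not special.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (c)$\Rightarrow$(b) follows from Shapiro's lemma, as $SL_n$ and $Sp_{2n}$ are special, and (b)$\Rightarrow$(a) is clear. It remains to find a counterexample when (c) fails.

By Theorem \ref{thm:reductive} we may assume that $G=\prod_iR_{F_i/k}G_i$, where each $G_i$ is an inner form of $SL_n$ or $Sp_{2n}$. Some factor $G'=G_i$, defined over $F=F_i$, is not split. By Lemmas \ref{lem:descent} and \ref{lem:inner}, we may assume that there is a homomorphism $SL_1(A)\to G'$ of index $1$ with $A$ non-split. Take $X$, $U$ and $\xi'$ from Proposition \ref{prop:rost}, and let $\xi$ be the $G$-torsor induced by $\xi'$. A $G$-torsor on $X$ with the same generic fibre as $\xi$ would project to a $G'$-torsor on $X_F$ with the same generic fibre as $\xi'$. The proposition excludes this.
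\end{proof}

\section{Proof of Theorem \ref{thm:PGL}}\label{sec:proof PGL}
Part (a) is a general position argument of the kind used in Serre's splitting theorem.

\begin{proof}[Proof of Theorem \ref{thm:PGL}(a)]
Let $D$ be an unramified central simple $K$-algebra of degree $n$. By purity for the Brauer group \cite{Ces19} and Gabber's theorem \cite{Gab81}, there is an Azumaya algebra $\BB$ on $X$ with $\BB_K$ Brauer equivalent to $D$. Put $b=\deg\BB$. The right $\BB_K$-module of dimension $nb$ has endomorphism algebra $D$. Extend it to a finitely generated $\BB$-module, and take a finite projective resolution. This gives projective $\BB$-modules $P_0$ and $P_1$ with $\rk P_1-\rk P_0=nb$.

\'Etale locally, the vector bundle $\Hom_\BB(P_0,P_1)$ is a bundle of $(r+n)\times r$ matrices. The non-injective ones have codimension $n+1>\dim X$. The bundle is globally generated and $k$ is infinite, so a general section is injective at every point. Its cokernel is a projective $\BB$-module of rank $nb$. The endomorphism algebra of this module is an Azumaya algebra with generic fibre $D$.
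\end{proof}

For part (b), put $m=n(n+1)$. The obstruction will be a Chern class of degree $n+1$.

\begin{lem}\label{lem:cn+1}
Let $\rho\in R(SL_m)$ have rank $n$, and suppose that $\mu_n$ acts on $\rho$ through the standard character. Then $c_{n+1}(\rho)\neq0$ in $\Qq[\sigma_2,\dots,\sigma_m]$.
\end{lem}
\begin{proof}
Let $p$ be a prime dividing $n$. Let $f$ be an integral symmetric function, homogeneous of degree $j$. We view $f$ as a virtual representation of $GL_m$, and write $s_i=\sum_tv_t^i$. For $1\leq i\leq m$, define $a_i(f)$ by the congruence $s_i(f)\equiv a_i(f)s_i$ modulo decomposable elements of $\Qq[s_1,\dots,s_m]$. The number $a_1(f)$ is an integer, and \eqref{eq:nabla} gives
\begin{equation}\label{eq:rank}
j\rk f=m\,a_1(f).
\end{equation}

Write $f$ as a rational polynomial in the power sums $\psi_l$, and put $D_l=l\,\partial/\partial\psi_l$. This derivation sends the elementary symmetric function $e_i$ to $(-1)^{l-1}e_{i-l}$, so it preserves integrality. As a virtual representation, $\psi_l$ has Chern character $m+\sum_{i\geq1}l^is_i/i!$. Hence
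\[
a_i(f)=\sum_{l\geq1}l^{i-1}\rk(D_lf).
\]
Now $D_lf$ has degree $j-l$. By \eqref{eq:rank}, its rank is divisible by $p$ unless $l\equiv j\pmod p$. If $j\equiv1\pmod p$, it follows that $a_i(f)\equiv a_1(f)\pmod p$.

Write $\rho=\sum_jf_j$, with $f_j$ homogeneous of degree $j\equiv1\pmod n$. By \eqref{eq:rank}, the numbers $\rk f_j/m=a_1(f_j)/j$ lie in $\Zz_{(p)}$, and
\[
\sum_ja_{n+1}(f_j)\equiv\sum_ja_1(f_j)\equiv\sum_j\frac{\rk f_j}{m}=\frac1{n+1}\equiv1\pmod p.
\]
So $s_{n+1}(\rho)$ is indecomposable in $\Qq[s_2,\dots,s_m]$. By Newton's identities the same is true of $c_{n+1}(\rho)$.
\end{proof}

To keep this class nonzero in dimension $n+1$, we use the following case of Nori's connectivity theorem.

\begin{thm}[Nori {\cite[Theorem 4]{Nor93}}]\label{thm:nori}
Let $B'$ be a smooth complex projective variety of dimension $e+c$, with a fixed projective embedding. Let $\Pi$ be the space of $c$-tuples of forms of a sufficiently large degree. For a small enough nonempty Zariski open set $\Pi^\circ\subset\Pi$, let $\mathcal X\subset B'\times\Pi^\circ$ be the universal zero locus. Then $H^{2e}(B'\times\Pi^\circ;\Qq)\to H^{2e}(\mathcal X;\Qq)$ is injective, and it remains so on shrinking $\Pi^\circ$.
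\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:PGL}(b)]
We begin with a projective approximation of the kind constructed by Ekedahl \cite{Eke09}. Over $\Qq$, put $H=SL_m/\mu_n$, $\Gamma=H\times\Gm$ and $\w\Gamma=SL_m\times\Gm$. Choose a faithful representation $V$ of $H$ and an integer $L>\dim H+2n+2$. Let $J=(\End(V)\oplus\Qq)^L$. The group $H$ acts by left multiplication on $\End(V)$ and trivially on $\Qq$, and $\Gm$ acts by scalars.

Let $J^\circ$ be the set of $(x_i,z_i)_i\in J$ such that some $z_i\det x_i$ is nonzero. These functions are homogeneous and $H$-invariant. So $J^\circ$ is a $\Gamma$-torsor over a smooth open subvariety $B^\circ$ of $B=\operatorname{Proj}\Qq[J]^H$. The complement of $J^\circ$ has codimension $L$, and that of $B^\circ$ has codimension at least $L-\dim H>2n+2$. In degrees at most $2n+2$,
\begin{equation}\label{eq:HB}
H^*(B^\circ(\Cc);\Qq)=\Qq[\sigma_2,\dots,\sigma_m,h],
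\end{equation}
where $h$ is the first Chern class of the standard character of $\Gm$. Embed $B$ in a projective space so that the hyperplane class on $B^\circ$ is a multiple of $h$.

Let $\ell_0,\dots,\ell_u$ be linear forms with indeterminate coefficients, where $u=\dim B-2n-2$. Let $k_1$ be the field generated over $\Qq$ by these coefficients. The section $B'=\{\ell_1=\dots=\ell_u=0\}$ lies in $B^\circ_{k_1}$. It is a smooth projective variety of dimension $2n+2$. By the Lefschetz theorem for quasi-projective varieties \cite[Part II, 1.2]{GM88}, we can choose an embedding $k_1\subset\Cc$ such that
\begin{equation}\label{eq:lefschetz}
H^{2n+2}(B^\circ(\Cc);\Qq)\to H^{2n+2}(B'(\Cc);\Qq)\quad\text{is injective.}
\end{equation}

Take $\Pi$ as in Theorem \ref{thm:nori}, with $e=c=n+1$, and put $k=k_1(\Pi)$. This field is purely transcendental over $\Qq$. Let $\bar X\subset B'_k$ be the generic complete intersection, and put
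\[
X_\infty=\bar X\cap\{\ell_0=0\},\qquad X=\bar X\setminus X_\infty.
\]
By Bertini's theorem, $X$ is a smooth affine $k$-variety of dimension $n+1$. Let $Y\to X$ be the pullback of the torsor $J^\circ\to B^\circ$.

Each of $\bar X$ and $X_\infty$ is the generic fibre of a family whose total space is a vector bundle over $B^\circ$. By homotopy invariance and localization, the maps
\begin{equation}\label{eq:onto}
CH^n(B^\circ)\to CH_0(X_\infty),\qquad R(\w\Gamma)\to K_0^{\w\Gamma}(Y)
\end{equation}
are surjective.

Let $\BB$ be the Azumaya algebra of degree $m$ on $X$ defined by $Y$ and $\Gamma\to PGL_m$. Its Brauer class is killed by $n$. The index of $\BB_K$ divides $n(n+1)$ and has only prime factors dividing $n$, so it divides $n$. Thus $\BB_K\cong M_{n+1}(D)$ with $\deg D=n$. The algebra $D$ is unramified. Indeed, write $D=\End_{\BB_K}(I)$. At a point $x$ of codimension one, a $\BB_x$-lattice in $I$ is projective, and its endomorphism algebra is an Azumaya order in $D$.

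Suppose that $D$ extends to an Azumaya algebra on $X$. By Lemma \ref{lem:morita}, $Y$ carries a $\w\Gamma$-equivariant vector bundle of rank $n$ on which $\mu_n$ acts through the standard character. By \eqref{eq:onto}, its class comes from some $\rho\in R(\w\Gamma)$ with the same rank and the same action of $\mu_n$. Rational $\w\Gamma$-equivariant Chow groups of $J^\circ$ and $Y$ agree with the rational Chow groups of $B^\circ$ and $X$ \cite{EG98}. So $c_{n+1}(\rho)$ is an element of $CH^{n+1}(B^\circ)_\Qq$ which vanishes on $X$.

Its restriction to $\bar X$ is therefore supported on $X_\infty$. By \eqref{eq:onto}, there is $\gamma\in CH^n(B^\circ)_\Qq$ such that $c_{n+1}(\rho)-h\gamma$ vanishes in $CH_0(\bar X)_\Qq$. This class then vanishes on the universal complete intersection over some nonempty open subset of $\Pi$. By Theorem \ref{thm:nori} and \eqref{eq:lefschetz}, its cohomology class in \eqref{eq:HB} is zero. Setting $h=0$ gives $c_{n+1}(\rho|_{SL_m})=0$, which contradicts Lemma \ref{lem:cn+1}.
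\end{proof}

\section{Virtual characters with few Chern classes}\label{sec:characters}
It remains to prove Lemma \ref{lem:rigid}. We show that, modulo $p^s$, the weights of $\rho$ occupy at most $N$ nonzero classes, and then we use the symmetry under $W$.

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
Let $\OO$ be the ring of integers of the unramified extension of $\Qq_p$ of degree $\rk\Lambda$. Fix an isomorphism of $\Zz_p$-modules $\Lambda\otimes\Zz_p\cong\OO$. It extends to a ring homomorphism $S^*\Lambda\to\OO$, through which we regard weights and Chern classes as elements of $\OO$. We normalize the valuation by $\ord p=1$.

Put $t=s(N+2)$. By Kaplansky's approximation theorem \cite{Kap50}, every continuous function $\OO\to\OO$ is a uniform limit of polynomials over $\OO[1/p]$. For each of the finitely many classes $\beta\in\OO/p^t\OO$, choose a polynomial $\phi_\beta$ whose values on $\OO$ are congruent modulo $p^t$ to those of the characteristic function of $\beta$. Let
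\[
M=N+1+\max_\beta\deg\phi_\beta.
\]

Suppose that $c_i(\rho)=0$ for $N<i\leq M$, and put
\[
g(x)=\sum_{i=0}^N(-1)^ic_i(\rho)x^{N+1-i}\in\OO[x].
\]
This polynomial is monic of degree $N+1$, and $g(0)=0$. For $N<j\leq M$, Newton's identity reads $\sum_{i=0}^N(-1)^ic_i(\rho)s_{j-i}(\rho)=0$, that is,
\[
\sum_\lambda m_\lambda\lambda^{j-N-1}g(\lambda)=0.
\]
Hence $\sum_\lambda m_\lambda\phi_\beta(\lambda)g(\lambda)=0$ for every $\beta$. Write $m(\beta)=\sum_{\lambda\in\beta}m_\lambda$, and use the same notation for classes modulo $p^s$. We obtain
\begin{equation}\label{eq:mass}
m(\beta)\,g(b)\equiv0\pmod{p^t}\qquad\text{for }b\in\beta.
\end{equation}

Let $\Omega$ be the set of nonzero classes $\alpha\in\Lambda/p^s\Lambda=\OO/p^s\OO$ with $m(\alpha)\not\equiv0\pmod{p^s}$. Each $\alpha\in\Omega$ contains a class $\beta$ with $m(\beta)\not\equiv0\pmod{p^s}$. For $b\in\beta$, the congruence \eqref{eq:mass} gives $\ord g(b)>t-s=s(N+1)$. So some root $x$ of $g$ in $\overline{\Qq}_p$ satisfies $\ord(b-x)\geq s$. A given root satisfies this for at most one class modulo $p^s$, and for the root $0$ that class is zero. Therefore $\Omega$ has at most $N$ elements.

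The set $\Omega$ is stable under $W$. Let $\alpha\in\Omega$, and consider its component in the factor $(\Zz/p^s)^n/\langle(1,\dots,1)\rangle$ that belongs to one of the groups $SL_n$. The stabilizer of this component has index at most $N<n$ in the symmetric group on $n$ letters. Since $n\geq5$, it contains all $3$-cycles. A $3$-cycle leaves some coordinate unchanged, so if it fixes a vector modulo $(1,\dots,1)$, it fixes the vector itself. Hence all coordinates are equal, and the component is zero. This holds for every factor, so $\alpha=0$, a contradiction. Thus $\Omega$ is empty.
\end{proof}

\end{document}
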